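\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\av}{\operatorname{av}}

\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}

\title[A Bernstein inequality for foliations]{A Bernstein inequality for
singular Riemannian foliations and the diameter of leaf spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{53C12, 53C20, 57S15}

\begin{document}

\begin{abstract}
We bound the second fundamental form and the O'Neill tensor of a principal
leaf of a singular Riemannian foliation in terms of its dimension, its
relative volume and the ambient curvature. It follows that leaf spaces of
compact $n$-manifolds with finite fundamental group and $|\sec|\leq1$ have
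diameter zero or at least $\epsilon(n)$. For the unit sphere one can take
$\epsilon(n)=c/n$, which gives the dimension-dependent diameter gap left open
by Gorodski, Lange, Lytchak and Mendes.
\end{abstract}

\maketitle

\section{Introduction}

This paper addresses a problem raised in~\cite{GLLM}, that of deciding how
small the leaf space of a singular Riemannian foliation can be.
A \emph{singular Riemannian foliation} $\F$ of a Riemannian manifold $M$ is a
partition into connected submanifolds, the leaves, whose tangent spaces are
spanned by smooth vector fields, and such that a geodesic orthogonal to one
leaf is orthogonal to all the leaves that it meets. Vectors orthogonal to a
leaf are called \emph{horizontal}. Leaves of maximal dimension are
\emph{regular}, the others are \emph{singular}, and regular leaves with
trivial holonomy are \emph{principal}. We always assume that $M$ is compact
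and connected and that the leaves are closed. The leaf space $X=M/\F$ is then
a compact metric space.

The basic examples are the orbit decompositions of isometric actions, and for
these much is known. Greenwald~\cite{Gw} bounded the diameter of a non-trivial
orbit space of the unit sphere $S^n$, $n\geq2$, from below in terms of~$n$.
A bound independent of $n$ was obtained in~\cite{Gre} for finite groups and
in~\cite{GLLM} in general, and it was extended in~\cite{CDZ} to irreducible
symmetric spaces of fixed rank. A bound depending on $M$ holds on every
compact homogeneous space with finite fundamental group~\cite{GLLM}.
For foliations, M\"unzner's theorem~\cite{Mu} settles the case of codimension
one in $S^n$, and there are finiteness theorems in codimension one under
bounded geometry~\cite{KLR}. In~\cite{GLLM} it is asked whether all foliations
of spheres admit a universal bound, and it is pointed out that not even a
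bound depending on $n$ is known. The available curvature estimates for leaf
spaces~\cite{LT,Ly} do not decide this, since their constants depend on the
foliation. Here we prove an estimate whose constants do not.

Let $L$ be a regular leaf and $\xi$ a horizontal vector at $x\in L$. Extend
$\xi$ to a local basic horizontal field and put
\[ B_\xi:T_xL\to T_xM,\qquad B_\xi u=\nabla_u\xi=-S_\xi u-A_\xi^*u, \]
where $S_\xi$ is the shape operator and $A$ is the O'Neill tensor. We write
$b(L)$ for the maximum of the operator norms $\|B_\xi\|$ over all unit
horizontal vectors along~$L$.

\begin{thm}
Let $\F$ be a singular Riemannian foliation of $M$ whose regular leaves have
dimension $\ell\geq1$ and codimension $m\geq1$. Assume that $|\sec|\leq1$ on
all planes containing a non-zero horizontal vector. Then the supremum $V$ of
the volumes of the principal leaves is finite, and the following hold.
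\begin{itemize}
\item[(a)] Every principal leaf $L$ satisfies
\[ b(L)\,\vol(L)\leq 200\,\ell\,V. \]
\item[(b)] The leaf space $X$ contains an open ball of radius $1/(1000\ell)$
that consists of regular leaves with $b\leq10^4\ell$. In particular,
$\diam X\geq1/(1000\ell)$ if $\F$ has a singular leaf.
\item[(c)] There is $\delta(m)>0$, depending only on $m$, with the following
property. Let $\Gamma$ be a group of isometries of $M$ that permutes the
leaves and induces a finite group on~$X$. If $\diam(X/\Gamma)<\delta(m)/\ell$,
then all leaves are regular, $X/\Gamma$ is an infranil orbifold and
$\pi_1(M)$ is infinite.
\end{itemize}
\end{thm}

\begin{cor}
For every $n$ there is $\epsilon(n)>0$ with the following property. If $M$ has
dimension~$n$, finite fundamental group and $|\sec|\leq1$, then the leaf space
of a singular Riemannian foliation of $M$, as well as the orbit space of a
compact group of isometries of $M$, is a point or has diameter at
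least~$\epsilon(n)$. For foliations of the unit sphere $S^n$ one can take
$\epsilon(n)=c/n$ with a universal constant $c>0$.
\end{cor}

Observe that nothing is assumed about the volume, the diameter or the
injectivity radius of~$M$, and that the codimension does not enter (a)
and~(b). The numerical constants have not been optimized, but the order
in~$\ell$ of the inequality in~(a) and of the radius in~(b) is sharp, see
Section~\ref{ex}. The Corollary settles the dimension-dependent problem
of~\cite{GLLM}. We do not settle the question of a universal bound for
foliations of round spheres. Our examples show that such a bound cannot
follow from the hypotheses of the Corollary alone.

The proof runs as follows. The normal exponential map carries a principal leaf
onto the other leaves, so its Jacobians along the leaf have integral at
most~$V$. On the unit sphere these Jacobians are norms of trigonometric
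polynomials of degree at most~$\ell$, and (a) is an analogue of Bernstein's
bound for the derivative of such a polynomial. For a general metric there is
no polynomial. We bound the Jacobian from below by a product of $\ell$
eigenvalues of a monotone family of symmetric matrices, each of which behaves
almost like a linear factor. Integrating the logarithm against a suitable
probability measure gives~(a) at one point of the leaf, and equifocality
carries it to the other points. A second application of the same estimates
gives~(b). Part~(c) then follows from the orbifold version~\cite{Gh,Di} of
Gromov's theorem on almost flat manifolds~\cite{Gro}.

We refer to~\cite{Mo,LT} for the basic theory of singular Riemannian
foliations. The use of the volume as a function on the quotient goes back
to~\cite{HL}. The monotone family of matrices is the one familiar from Morse
index theory, and the measure is obtained by balayage, as in classical
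logarithmic potential theory.

\section{The examples}\label{ex}

In this section we discuss to what extent the Theorem can be improved.

\subsection{A chain of three-spheres}
The following is a finite-dimensional version of the parallel transport map
of~\cite{TT}. Let $M=(S^3)^k$, where each factor is the group of unit
quaternions with the round metric of radius~$r$. The group $(S^3)^k$ acts
isometrically by $(g\cdot x)_i=g_ix_ig_{i+1}^{-1}$, with indices modulo~$k$.
Its orbits are the preimages of the conjugacy classes under
$\mu(x)=x_1\cdots x_k$. Thus $\ell=3k-1$, $m=1$, and there are two singular
leaves.

The differential of $\mu$ is a sum of $k$ isometries. Hence $\mu$ is a
Riemannian submersion onto the sphere of radius $r/\sqrt k$, and $X$ is an
interval of length $\pi r/\sqrt k$. Moreover, every component of a unit
horizontal vector has length $1/\sqrt k$, so its Jacobi operator has norm
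$1/(kr^2)$.

For $r=1/\sqrt k$ the hypothesis of the Theorem holds and
$\diam X=3\pi/(\ell+1)$. This shows that the radius in~(b) has the right
order. Every principal leaf has a focal point within distance $\pi/(2k)$. By
the description of focal points in Subsection~\ref{base} and
inequality~(\ref{close}), it has $b\geq2k/\pi-1/2$ if $k\geq4$. Applying this
to the leaf of largest volume, we see that (a) has the right order too.

For $r=1$ we have a simply connected manifold with $0\leq\sec\leq1$ and
$\diam X=\pi/\sqrt k$. Therefore the constant $\epsilon(n)$ in the first
assertion of the Corollary must depend on~$n$.

\subsection{Two elementary cases}
A parallel of radius $\theta$ in the unit sphere $S^2$ has
$b=|\cot\theta|$ and length $2\pi\sin\theta$. So the ratio $V/\vol(L)$ in~(a)
cannot be replaced by a smaller power of it. The foliation of
$S^\ell\times S^1$ by the spheres $S^\ell\times\{p\}$, with a short circle
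factor, shows that the fundamental group must be restricted in the Corollary.

\section{Proof of the Theorem}

From now on $M$ and $\F$ satisfy the hypotheses of the Theorem, and we put
\[ \Lambda=12\ell. \]

\subsection{An estimate for Jacobi fields}\label{jac}

This subsection deals only with ordinary differential equations. Let $R(t)$,
$|t|\leq\frac12$, be a continuous family of symmetric operators on $\R^n$ with
$\|R(t)\|\leq1$. Let $E\subset\R^n$ be a subspace of dimension~$\ell$, with
inclusion $\iota$ and orthogonal projection~$P$. Let $B=-S+N:E\to\R^n$, where
$S:E\to E$ is symmetric and $N:E\to E^\perp$. Define $J(t):E\to\R^n$ and
$j(t)$ by
\[ J''+RJ=0,\qquad J(0)=\iota,\qquad J'(0)=B,\qquad j=\det(J^*J)^{1/2}. \]

Denote by $Y_0$, $Y_1$ the matrix solutions of the same equation with
$Y_0(0)=Y_1'(0)=I$ and $Y_0'(0)=Y_1(0)=0$, so that $J=Y_0\iota+Y_1B$. Put
$U=Y_1/t$. Picard iteration gives
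\begin{equation}\label{picard}
\|Y_0-I\|\leq\cosh t-1\leq\tfrac35t^2,\qquad
\|U-I\|\leq\frac{\sinh t}t-1\leq\tfrac15t^2.
\end{equation}
In particular $Y_1(t)$ is invertible for $t\neq0$. We use the variable
$\tau=1/t$, so $|\tau|\geq2$, and set
\[ T(\tau)=Y_1(t)^{-1}Y_0(t),\qquad G(\tau)=PT(\tau)\iota-S,\qquad
N_\tau=N+(I-P)T(\tau)\iota. \]

\begin{lem}\label{eig}
The operator $G(\tau)$ is symmetric. Let
$\lambda_1(\tau)\leq\cdots\leq\lambda_\ell(\tau)$ be its eigenvalues and
$\kappa_1\geq\cdots\geq\kappa_\ell$ those of~$S$. Then
\begin{equation}\label{close}
|\lambda_i(\tau)-(\tau-\kappa_i)|\leq1/|\tau|,
\end{equation}
and for $\tau\geq\tau'$ of the same sign,
\begin{equation}\label{mono}
\lambda_i(\tau)-\lambda_i(\tau')\geq(\tau-\tau')\Bigl(1-\frac1{2\tau\tau'}\Bigr).
\end{equation}
Moreover $\|N_\tau-N\|\leq\frac12$ and
\begin{equation}\label{lower}
j(t)^2\geq e^{-\ell t^2/2}\,t^{2\ell}\det\bigl(G(\tau)^2+N_\tau^*N_\tau\bigr).
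\end{equation}
\end{lem}

\begin{proof}
Since $T-\tau I=\tau U^{-1}(Y_0-U)$ and $\|U^{-1}\|\leq\frac{20}{19}$, we get
$\|T-\tau I\|\leq1/|\tau|$ from~(\ref{picard}). The Wronskian identities
$Y_1^*Y_1'=(Y_1')^*Y_1$ and $(Y_1')^*Y_0-Y_1^*Y_0'=I$ give
$dT/dt=-(Y_1^*Y_1)^{-1}$. Hence
\[ \frac{dT}{d\tau}=(U^*U)^{-1}\geq\bigl(1+\tfrac15t^2\bigr)^{-2}I
\geq\Bigl(1-\frac1{2\tau^2}\Bigr)I. \]
In particular the skew part of $T$ is locally constant. It tends to zero as
$|\tau|\to\infty$, so $T$ and $G$ are symmetric. Now (\ref{close}) follows
from Weyl's inequalities for eigenvalues, and so does~(\ref{mono}) after
integrating the last display. The bound on $N_\tau-N$ holds because
$(I-P)\iota=0$. Finally, $J=tU(T\iota+B)=tU(G+N_\tau)$, the operators $G$ and
$N_\tau$ have orthogonal images, and the singular values of $U$ are at least
$1-t^2/5\geq e^{-t^2/4}$. This proves~(\ref{lower}).
\end{proof}

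For a function $f$ on $[-\frac12,\frac12]$ that is bounded from above, we
introduce the mean
\[ \langle f\rangle=\frac1{2\Lambda}\int_0^\Lambda
\bigl(f(1/\tau)+f(-1/\tau)\bigr)\,d\sigma,\qquad\text{where }
\tau=\sqrt{4+\sigma^2}. \]
It is the integral of $f$ against a probability measure that depends only
on~$\ell$.

\begin{lem}\label{pot}
We have:
\begin{itemize}
\item[(i)] $\langle\log j\rangle\geq\frac12\log\det(I+S^2/\Lambda^2)-1$;
\item[(ii)] $\|B\|\leq e^2\Lambda\exp\langle\log j\rangle$;
\item[(iii)] $j(t)j(-t)\geq\exp\bigl(-(5\ell+2\tr S^2)t^2\bigr)$ whenever
$(2+\|S\|^2)t^2\leq\frac12$.
\end{itemize}
\end{lem}

\begin{proof}
We repeatedly use that $1-x\geq e^{-2x}$ for $0\leq x\leq\frac12$. Fix $i$ and
write $\lambda=\lambda_i$, $\kappa=\kappa_i$. By~(\ref{close}), for
$\tau\geq2$ we have
\begin{equation}\label{far}
|\lambda(\tau)\lambda(-\tau)|\geq(\tau-1/\tau)^2-\kappa^2\geq\tau^2-2-\kappa^2
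\qquad\text{if }\tau-1/\tau\geq|\kappa|.
\end{equation}
Under the assumption of~(iii), this gives
$t^2|\lambda(\tau)\lambda(-\tau)|\geq e^{-2(2+\kappa^2)t^2}$. Multiplying over
$i$ and using~(\ref{lower}), we obtain~(iii).

Next we claim that there is $z\geq2$ such that $|\kappa|\leq z+1/z$ and
\begin{equation}\label{factor}
|\lambda(\tau)\lambda(-\tau)|\geq e^{-18/\tau^2}|\tau^2-z^2|
\qquad\text{for all }\tau\geq2.
\end{equation}
Only (\ref{close}) and~(\ref{mono}) will be used. They are preserved if
$\lambda(\tau)$ and $\kappa$ are replaced by $-\lambda(-\tau)$ and $-\kappa$,
so we may assume $\kappa\geq0$. Let $z$ be the smallest $\tau\geq2$ with
$\lambda(\tau)\geq0$. Then $\kappa\leq z+1/z$. If $z>2$, then also
$\lambda(z)=0$ and $\kappa\geq z-1/z$.

Suppose first that $\tau\geq2z$. Then (\ref{far}) applies, $\tau\geq4$ and
$\tau^2-z^2\geq\frac34\tau^2$, so
\[ |\lambda(\tau)\lambda(-\tau)|\geq\tau^2-z^2-\tfrac{17}4
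\geq(\tau^2-z^2)(1-6/\tau^2)\geq e^{-12/\tau^2}(\tau^2-z^2). \]
Suppose now that $2\leq\tau\leq2z$. By~(\ref{mono}),
\[ |\lambda(\tau)|\geq|\tau-z|\Bigl(1-\frac1{2\tau z}\Bigr)
\geq e^{-2/\tau^2}|\tau-z|. \]
By~(\ref{close}), $|\lambda(-\tau)|\geq\tau+\kappa-1/\tau$. If $z>2$, this is
at least $(\tau+z)(1-1/(\tau z))\geq e^{-4/\tau^2}(\tau+z)$. If $z=2$, then
$\tau\leq4$ and it is at least
$\frac38(\tau+2)\geq e^{-16/\tau^2}(\tau+z)$. This proves~(\ref{factor}).

Put $y=\sqrt{z^2-4}$. For $\tau^2=4+\sigma^2$ we have
\[ \frac{|\tau^2-z^2|}{\tau^2}=\frac{|1-y^2/\sigma^2|}{1+4/\sigma^2}. \]
Since $\int_0^\infty\log(1+4/\sigma^2)\,d\sigma=2\pi$ and
$\int_0^\infty\tau^{-2}\,d\sigma=\pi/4$, inequality~(\ref{factor}) yields
\[ \bigl\langle\log|t\lambda(1/t)|\bigr\rangle\geq
\Phi(y/\Lambda)-\frac{13\pi}{4\Lambda}, \]
where
\[ \Phi(s)=\frac12\int_0^1\log\Bigl|1-\frac{s^2}{\sigma^2}\Bigr|\,d\sigma
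=\frac{(1+s)\log(1+s)+(1-s)\log|1-s|}2. \]
For $s>0$, $s\neq1$, we have
$\Phi'(s)=\operatorname{artanh}\min\{s,1/s\}\geq s/(1+s^2)$. Hence
$\Phi(s)\geq\frac12\log(1+s^2)$. Furthermore $\kappa^2\leq y^2+\frac{25}4$ and
$\langle t^2\rangle\leq\pi/(4\Lambda)$. Summing over $i$, we get
\begin{equation}\label{sum}
\Bigl\langle\log\bigl(e^{-\ell t^2/4}|t|^\ell|\det G|\bigr)\Bigr\rangle
\geq\tfrac12\log\det(I+S^2/\Lambda^2)
-\frac\ell\Lambda\Bigl(\frac{13\pi}4+\frac{25}{8\Lambda}+\frac\pi{16}\Bigr).
\end{equation}
The last bracket is less than~$12$, so (i) follows from~(\ref{lower}).

For (ii), put $s=\|S\|$ and $a=\max\{\|N\|-\frac12,0\}$. For the values of
$\tau$ that occur in the mean, $\|G\|\leq\Lambda+1+s$, and thus
$\|G\|^2\leq3(\Lambda^2+s^2)$. If $G$ is invertible, then
\[ \det(G^2+N_\tau^*N_\tau)\geq(\det G)^2\bigl(1+\|N_\tau G^{-1}\|^2\bigr)
\geq(\det G)^2\Bigl(1+\frac{a^2}{3(\Lambda^2+s^2)}\Bigr), \]
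and the outer inequality is trivial otherwise. Together with (\ref{lower})
and~(\ref{sum}) this gives
\[ \exp\bigl(2\langle\log j\rangle+2\bigr)\geq
\Bigl(1+\frac{s^2}{\Lambda^2}\Bigr)\Bigl(1+\frac{a^2}{3(\Lambda^2+s^2)}\Bigr)
=\frac{\Lambda^2+s^2+a^2/3}{\Lambda^2}\geq\frac{\|B\|^2}{6\Lambda^2}, \]
because $\|B\|^2\leq s^2+\|N\|^2\leq s^2+2a^2+\frac12$. Since $6<e^2$,
(ii) follows.
\end{proof}

\subsection{The endpoint maps}\label{end}

The regular leaves fill an open and dense subset of $M$, on which $\F$ is a
Riemannian foliation whose leaf space is a Riemannian orbifold. The principal
leaves fill a smaller open and dense subset $M_0$, and the projection
$M_0\to X_0=M_0/\F$ is a Riemannian submersion onto a manifold~\cite{Mo}.

Fix a principal leaf $L$, and let $W$ be the tangent space of $X_0$ at~$L$.
Every $w\in W$ lifts to a basic horizontal field $x\mapsto w_x$ along~$L$ and
defines a map
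\[ \eta_w:L\to M,\qquad\eta_w(x)=\exp_x(w_x). \]
The equifocality theorem (\cite{AT}, see also~\cite[\S4]{LT}) says that
$\eta_w(L)$ is contained in a single leaf $L_w$, for every $w\in W$. We denote
by $\Jac\eta_w\geq0$ the $\ell$-dimensional Jacobian of~$\eta_w$.

\begin{lem}\label{vol}
If $L_w$ is principal, then $\eta_w:L\to L_w$ is a diffeomorphism. Moreover,
$V<\infty$ and $\int_L\Jac\eta_w\leq V$ for all $w\in W$.
\end{lem}

\begin{proof}
The geodesics $t\mapsto\eta_{tw}(x)$, $x\in L$, all have the same projection
to~$X$. If $L_w$ is principal, their velocities at $t=1$ are therefore values
of a single basic field $w'$ along~$L_w$. The endpoint map of $-w'$ sends
$L_w$ into $L$ and is a left inverse of~$\eta_w$. So $\eta_w$ is an embedding
between closed connected manifolds of the same dimension, hence a
diffeomorphism.

The function $f(w)=\int_L\Jac\eta_w$ is continuous on $W$ and equals
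$\vol(L_w)$ if $L_w$ is principal. Every leaf is of the form $L_w$ with
$|w|\leq\diam X$, so $V$ is finite. The map $(x,w)\mapsto\eta_w(x)$ is the
normal exponential map of~$L$. Focal points are isolated on each normal
geodesic, so it is a local diffeomorphism on a dense set. It follows that
$L_w$ is principal for a dense set of vectors~$w$, and therefore $f\leq V$
everywhere.
\end{proof}

Let $\xi\in W$ be a unit vector and $x\in L$. We trivialize $TM$ along the
horizontal geodesic $\gamma_x(t)=\eta_{t\xi}(x)$ by parallel transport. Its
Jacobi operator has norm at most~$1$, so we are in the situation of
Subsection~\ref{jac}, with $E=T_xL$ and
\[ B_x=B_{\xi_x},\qquad S_x=S_{\xi_x},\qquad N_x=-A_{\xi_x}^*. \]
Here $J(t)$ is the differential of $\eta_{t\xi}$ at~$x$, and
$j_x(t)=\Jac\eta_{t\xi}(x)$. Write $\av$ for the average over $x\in L$ and put
$\rho=V/\vol(L)\geq1$. Jensen's inequality and Lemma~\ref{vol} give
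\begin{equation}\label{jensen}
\av\log j_x(t)\leq\log\rho\quad\text{for all }t,
\qquad\text{and hence}\qquad\av\langle\log j_x\rangle\leq\log\rho.
\end{equation}
The order of integration may be changed because $\log j_x(t)$ is bounded from
above.

\subsection{Change of base point}\label{base}

The norm of $B_x$ need not be constant along~$L$, but it cannot vary much.

\begin{lem}\label{change}
For all $x$, $y\in L$ we have $\|B_y\|\leq2\|B_x\|+4$.
\end{lem}

\begin{proof}
Let $\zeta\in W$ be a unit vector orthogonal to~$\xi$. O'Neill's formula
\begin{equation}\label{oneill}
\sec_X(\xi,\zeta)=\sec_M(\xi_x,\zeta_x)+3|A_{\xi_x}\zeta_x|^2
\end{equation}
shows that $|A_{\xi_x}\zeta_x|^2$ varies by at most $\frac23$ along~$L$. Since
$A_\xi\xi=0$, we deduce that $\|N_y\|\leq\|N_x\|+1$. It remains to prove that
$\|S_y\|\leq\|S_x\|+3$.

Suppose that $L$ has no focal points on $\gamma_x$ for $|t|<r$. Then the
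differential of $\eta_{t\xi}$ is injective at~$x$, so $L_{t\xi}$ is regular
for $|t|<r$. On this interval $\gamma_x$ and $\gamma_y$ stay in the regular
part and project to the same orbifold geodesic. For a regular Riemannian
foliation, the focal points of a leaf along a horizontal geodesic correspond
to the conjugate points along its projection~\cite{ON}. Hence $L$ has no focal
points on $\gamma_y$ for $|t|<r$ either.

In the notation of Subsection~\ref{jac}, an $L$-Jacobi field has the form
$Y_0u+Y_1(-Su+v)$ with $u\in E$ and $v\in E^\perp$. It vanishes at
$t=1/\tau$, $|\tau|\geq2$, if and only if $T(\tau)u-Su+v=0$. Therefore $t$ is a
focal time if and only if $G(\tau)$ is singular.

Put $s=\|S_x\|$. By~(\ref{close}), there is no focal time with $|\tau|>s+2$
on~$\gamma_x$, and so there is none on~$\gamma_y$. If $S_y$ had an eigenvalue
$\kappa_i$ with $|\kappa_i|>s+3$, then by~(\ref{close}) the corresponding
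function $\lambda_i$ would vanish somewhere in
$[\kappa_i-\frac12,\kappa_i+\frac12]$, a contradiction.
\end{proof}

We can now prove~(a). By~(\ref{jensen}) there is $x\in L$ with
$\langle\log j_x\rangle\leq\log\rho$, and Lemma~\ref{pot}(ii) gives
$\|B_x\|\leq e^2\Lambda\rho$. By Lemma~\ref{change},
\[ \|B_y\|\leq24e^2\ell\rho+4\leq200\,\ell\rho \]
for all $y\in L$. Since the unit vector $\xi\in W$ was arbitrary,
$b(L)\leq200\,\ell\rho$.

\subsection{A ball of regular leaves}\label{ball}

We choose the principal leaf $L$ so that $\rho\leq2$, and show that the open
ball of radius $1/(1000\ell)$ around it has the properties stated in~(b).
Every leaf in this ball is of the form $L_{t\xi}$ with $|\xi|=1$ and
$0\leq t<1/(1000\ell)$. By~(a), $\|S_x\|\leq400\ell$ for all $x\in L$, so
Lemma~\ref{pot}(iii) applies. In particular $j_x(t)>0$, and $L_{t\xi}$ is
regular.

From $\log(1+u)\geq u/(1+u)$ we obtain
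\[ \tr S_x^2\leq(\Lambda^2+\|S_x\|^2)\log\det(I+S_x^2/\Lambda^2). \]
Lemma~\ref{pot}(i) and~(\ref{jensen}) then give
\[ \av\tr S_x^2\leq(12^2+400^2)\,\ell^2\cdot2(1+\log2)\leq6\cdot10^5\ell^2. \]
Hence $\av\log j_x(t)+\av\log j_x(-t)\geq-2$ by Lemma~\ref{pot}(iii). The
second summand is at most $\log2$ by~(\ref{jensen}), so
$\av\log j_x(t)\geq-2-\log2$. If $L_{t\xi}$ is principal, Lemma~\ref{vol} and
Jensen's inequality yield
\[ \vol(L_{t\xi})=\vol(L)\,\av j_x(t)\geq\frac V2\cdot\frac1{2e^2}
\geq\frac V{30}, \]
and (a) shows that $b(L_{t\xi})\leq6000\ell$. The tensor $B$ is continuous on
the regular part and the principal leaves are dense, so the same bound holds
for all leaves in the ball. This proves~(b).

\subsection{End of the proof}

We use the almost flat theorem for orbifolds (\cite{Gh}, see also~\cite{Di}):
there is $\alpha(m)>0$ such that every compact Riemannian orbifold of
dimension~$m$ with $\max|\sec|\cdot\diam^2<\alpha(m)$ is infranil. In
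particular, such an orbifold is the quotient of a simply connected nilpotent
Lie group by a properly discontinuous and cocompact action of its orbifold
fundamental group, which is therefore infinite. Put
\[ \delta(m)=\min\bigl\{10^{-3},\ \tfrac12\cdot10^{-4}\sqrt{\alpha(m)}\bigr\}, \]
and suppose that $\diam(X/\Gamma)<\delta(m)/\ell$. Then every leaf is mapped
by some element of $\Gamma$ into the ball of Subsection~\ref{ball}. So all
leaves are regular and satisfy $b\leq10^4\ell$. Thus $X$ and $X/\Gamma$ are
compact Riemannian orbifolds, with $|\sec|\leq4\cdot10^8\ell^2$
by~(\ref{oneill}). It follows that $X/\Gamma$ is infranil. Since
$X\to X/\Gamma$ is a finite orbifold covering, the orbifold fundamental group
of $X$ is infinite. It is a quotient of $\pi_1(M)$, because the leaves are
connected~\cite[Appendix~D]{Mo}. This proves~(c) and completes the proof of
the Theorem.

We turn to the Corollary. For a foliation with $1\leq\ell\leq n-1$, apply~(c)
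with $\Gamma$ trivial. For a non-transitive compact group $\Gamma$ of
isometries of positive dimension, apply~(c) to the foliation by the orbits of
its identity component. In the remaining cases the quotient is $M/\Gamma$ for
a finite, possibly trivial, group~$\Gamma$. This orbifold has finite
fundamental group and $|\sec|\leq1$, so its diameter is at least
$\sqrt{\alpha(n)}$. We can therefore take for $\epsilon(n)$ the minimum of
$\sqrt{\alpha(n)}$ and the numbers $\delta(n-\ell)/\ell$, $1\leq\ell\leq n-1$.

Finally, let $M$ be the unit sphere and $1\leq\ell\leq n-1$. If there is a
singular leaf, then $\diam X\geq1/(1000n)$ by~(b). Otherwise, by~\cite{GG,LW},
$\F$ is either given by an isometric group action or is the Hopf fibration
$S^{15}\to S^8$. In the first case $\diam X$ is bounded from below by a
universal constant~\cite[Main Theorem]{GLLM}, and in the second it
equals~$\pi/2$. This proves the Corollary.

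\end{document}
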